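\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\s}{\hfill\blacksquare}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\gp}[1]{#1\mbox{-}\mathcal Gproj}
\newcommand{\sgp}[1]{\underline{#1\mbox{-}\mathcal Gproj}}
\newcommand{\ot}{\otimes^{\mathbf L}}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\lie}{\mathfrak l}
\newcommand{\Cc}{\check C}
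\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Derived categories and Gorenstein-projective modules]
{Triangular matrix algebras, derived categories, and Gorenstein-projective modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero we construct a finite-dimensional
algebra $R$ whose stable category of Gorenstein-projective modules is
the bounded derived category of the field. For every algebra $\Lambda$
of finite global dimension, the stable category of
Gorenstein-projective $R\otimes\Lambda$-modules is then $D^b(\Lambda)$.
Every perpendicular category in $D^b(\Lambda)$, and the category of
perfect complexes over an arbitrary finite-dimensional algebra, is also
the stable category of Gorenstein-projective modules of some
finite-dimensional algebra.

As applications, the monomorphism category $\mathcal S_n(\gp{R})$ is
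determined for all $n$, and the second Brauer--Thrall conjecture is
shown to fail for Gorenstein-projective modules.
\end{abstract}

\maketitle

\centerline{\bf Introduction}

\vskip10pt

Throughout $k$ is a field of characteristic zero. An algebra, unless it
is called a dg algebra or is otherwise specified, is a
finite-dimensional $k$-algebra. We write $\gp{A}$ for the Frobenius
category of finitely generated Gorenstein-projective left $A$-modules,
and $\sgp{A}$ for its stable category, which is triangulated.

\vskip5pt

P. Zhang [Z] proved that, for a Gorenstein algebra $A$, the
Gorenstein-projective modules over the triangular matrix algebra
$T_n(A)$ form the monomorphism category $\mathcal S_n(\gp{A})$, and he
studied when monomorphism categories have finite type. X. H. Luo and
Zhang [LZ] extended the description to all algebras and all acyclic
quivers $Q$. For the algebra of dual numbers, C. M. Ringel and Zhang
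[RZ1] identified the resulting stable category with the orbit category
$D^b(kQ)/[1]$. Derived categories themselves occur as stable categories
of {\it graded} modules, by D. Happel's theorem [H1], but they do not
survive when the grading is forgotten.

\vskip5pt

There are reasons for this. If $A$ is Gorenstein, then $\sgp{A}$ is the
singularity category of $A$ ([Buc], [H2]), and a non-zero singularity
category has no tilting object [CLZZ]. For arbitrary $A$, a non-zero
tilting object would be a non-projective Gorenstein-projective module
without self-extensions, which the Auslander--Reiten conjecture
forbids. That conjecture was recently disproved by such a module, in
characteristic two [O]. This exhibits one object of $\sgp{A}$, and
leaves open what the whole category can be.

\vskip5pt

The problem addressed here is: which triangulated categories are of the
form $\sgp{A}$? The key result is that there is an algebra $R$ with
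$$\sgp{R}\ \cong\ D^b(k).$$
See Theorem 3.1. Thus the non-projective indecomposable
Gorenstein-projective $R$-modules are the syzygies and cosyzygies of a
single module, and no non-zero stable map connects two different ones.

\vskip5pt

This algebra is universal in the following sense. For every algebra
$\Lambda$ of finite global dimension we have
$\sgp{(R\otimes\Lambda)}\cong D^b(\Lambda)$, and the perpendicular
category of any object of $D^b(\Lambda)$ is realized by a one-point
extension of $R\otimes \Lambda$ (Theorem 4.1). Consequently {\it every}
Hom-finite, idempotent complete, algebraic triangulated category with a
tilting object is of the form $\sgp{A}$ (Corollary 4.2). In particular
the stable category of $\mathcal S_n(\gp{R})$ is the derived category of
a quiver of type $\mathbb A_n$ (Corollary 4.3).

\vskip5pt

The second Brauer--Thrall conjecture, a theorem for module categories
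over algebraically closed fields ([Ba], [Bo]), says that infinite type
forces infinite families in infinitely many dimensions. Analogues for
Gorenstein-projective modules over certain commutative rings were
proved in [CJRSW]. The general analogue is false: $R$, and each
$T_n(R)$, has infinitely many indecomposable Gorenstein-projective
modules, but only finitely many in each dimension (Theorem 5.1).

\vskip5pt

We first find $D^b(k)$ among the modules over a dg algebra of
differential operators (Section 2), and then transport it to a
finite-dimensional algebra (Section 3). Several ideas are borrowed.
Killing the $3$-cocycle of $\mathfrak{sl}_2$ by a variable of degree two
is the construction of the string Lie $2$-algebra [BC]. Replacing a
filtered algebra by a localization of a triangular one follows [Be] and
[NRS], and the Koszul duality is that of [BGG]. The use of one extra
module to destroy total reflexivity goes back to [JS] and [RZ2].
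Cancelling self-extensions by gluing over a triangular matrix algebra
is, as far as we recall, also the strategy of [O]. No result of [O] is
used.

\section{\bf Triangular matrix algebras}

This section contains the three general facts on triangular matrix
algebras that will be needed.

\subsection{} \ For a dg algebra $T$, let $D(T)$ be the derived category
of left dg modules, $\per T$ the subcategory of perfect modules, and
$D^b(T)$ the subcategory of modules with finite-dimensional total
cohomology [K]. Dg algebras and dg bimodules are considered up to
quasi-isomorphism, and cofibrant models are chosen when a morphism has
to be represented strictly. In a triangulated category we put
$$\Hom^*(X,Y)=\bigoplus_{i\in\mathbb Z}\Hom(X,Y[i]),\qquad
X^\perp=\{Y\mid \Hom^*(X,Y)=0\},$$
and $\thick(X)$ is the thick subcategory generated by $X$.

A dg algebra $T$ is {\it triangular with diagonal $E$} if $1$ is a sum of
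closed orthogonal idempotents $\ep_0,\dots,\ep_m$ whose {\it entries}
$T_{ij}=\ep_iT\ep_j$ satisfy $T_{ii}=E$, and $T_{ij}=0$ for $i<j$. The
{\it components} of a $T$-module $Y$ are the $E$-modules $\ep_iY$.

\begin{lem} \ Let $T$ be triangular with diagonal $E$, and let
$\mathcal X\subseteq D(E)$ be a thick subcategory stable under all the
functors $T_{ij}\ot_E-$. Then a $T$-module has all its components in
$\mathcal X$ if and only if it lies in the thick subcategory generated
by the modules $T\ep_i\ot_EX$, with $X\in\mathcal X$.

In particular, if the entries are perfect left $E$-modules, then a
$T$-module is perfect if and only if its components are perfect.
\end{lem}

\noindent{\bf Proof.} \ The generators have their components in
$\mathcal X$. Conversely, let $Y$ have its components in $\mathcal X$,
and let $i$ be least with $\ep_iY\ne0$ in $D(E)$. The cone of
$T\ep_i\ot_E\ep_iY\to Y$ has its components in $\mathcal X$, and those
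of index $\le i$ vanish. Now use descending induction on $i$. $\s$

\subsection{} \ Let $A$ be an algebra. Call a complex of $A$-bimodules
{\it biperfect} if it is perfect on each side, and {\it negligible} if
it is perfect over $A\otimes A^{op}$. A negligible complex $C$ is
biperfect. Moreover, $C\ot_AM$ is negligible for biperfect $M$, and
$C\ot_AY$ is perfect for $Y\in D^b(A)$.

\begin{prop} \ Let $A$ be a self-injective algebra, and $T$ a triangular
dg algebra with diagonal $A$ and biperfect entries. Then there is a
Gorenstein algebra $B$ with a triangle-equivalence
$$D^b(T)/\per T\ \cong\ \sgp{B}.$$
\end{prop}

\noindent{\bf Proof.} \ Replacing each $T\ep_i$ by a shift
$T\ep_i[n_i]$ shifts the entries of $T$, and changes neither $D^b(T)$
nor $\per T$. We claim that after such a replacement there is a morphism
$f:T\to B$ of triangular dg algebras, equal to the identity on the
diagonal, such that $B$ is an algebra (in degree zero) and the cones
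$C_{ij}$ of the maps $T_{ij}\to B_{ij}$ are negligible.

We use induction on $m$, the case $m=0$ being trivial. Write
$T=\left(\begin{smallmatrix}A&0\\ M&T'\end{smallmatrix}\right)$, and let
$f':T'\to B'$ be given by induction. By Lemma 1.1, applied to
$T'\otimes A^{op}$, the bimodule $M$ lies in the thick subcategory
generated by the $T'\ep_i\ot_AM_0$ with $M_0$ biperfect. Hence the cone
of $M\to M'=B'\ot_{T'}M$ has negligible components. In particular $M'$
has finite-dimensional cohomology, so it is represented by a bounded
above complex $P$ of finitely generated projective
$B'\otimes A^{op}$-modules. For large $n$, brutal truncation gives a
triangle
$$P^{>-n}\longrightarrow P\longrightarrow N[n]\longrightarrow$$
in which $N$ is a finite-dimensional bimodule. The components of
$P^{>-n}$ are negligible, since the entries of $B'$ are perfect left
$A$-modules. So $f'$ and the composite $M\to M'\to N[n]$ define a
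morphism
$T\to\left(\begin{smallmatrix}A&0\\ N[n]&B'\end{smallmatrix}\right)$
with negligible cones. Shifting the summand of index $0$ proves the
claim.

The entries of $B$ are biperfect. Since $A$ is self-injective, so are
their $k$-duals. By Lemma 1.1 the $k$-dual of $B$ has finite projective
dimension on both sides, that is, $B$ is Gorenstein.

The functor $B\ot_T-$ and restriction along $f$ are adjoint. By Lemma
1.1 both preserve $D^b$ and $\per$, so they induce an adjoint pair
between $D^b(T)/\per T$ and $D^b(B)/\per B$. For $Y\in D^b(A)$, the cone
of the unit at $T\ep_j\ot_AY$ has the perfect components
$C_{ij}\ot_AY$. These modules generate $D^b(T)$, so the unit is
invertible on the quotient. Restriction also reflects perfectness, by
Lemma 1.1. Hence the counit is invertible too. Finally
$D^b(B)/\per B\cong\sgp{B}$, because $B$ is Gorenstein ([Buc], [H2]).
$\s$

\subsection{} \ For an algebra $B$ and a $B$-module $L$, put
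$\nu L=\Hom_k(\Hom_B(L,B),k)$, and consider the one-point extension
$$B[L]=\begin{pmatrix}B&\nu L\\ 0&k\end{pmatrix}.$$
The next lemma is a variant of the known descriptions of
Gorenstein-projective modules over triangular matrix algebras (compare
[XZ]).

\begin{lem} \ Let $B$ be any algebra and $L\in\gp{B}$. Then
$\sgp{B[L]}$ is triangle-equivalent to the subcategory $L^\perp$ of
$\sgp{B}$.
\end{lem}

\noindent{\bf Proof.} \ For any algebra, the stable category of
Gorenstein-projective modules is the homotopy category of totally
acyclic complexes of finitely generated projective modules.

The projective $B[L]$-modules are the sums
$\binom{P}{0}\oplus\binom{\nu L\otimes V}{V}$, where $P$ is a projective
$B$-module and $V$ is a vector space. There are no non-zero maps from
the second summand to modules of the first kind. So a complex of
projective modules has a subcomplex
$\binom{\nu L\otimes V^\bullet}{V^\bullet}$, with quotient
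$\binom{P^\bullet}{0}$. If the complex is acyclic, then $V^\bullet$ is
contractible, and the complex is homotopy equivalent to
$\binom{P^\bullet}{0}$. The latter is totally acyclic if and only if
$P^\bullet$ is totally acyclic and $\Hom_B(P^\bullet,\nu L)$ is acyclic.

Now $\Hom_B(P^\bullet,\nu L)$ is the $k$-dual of
$\Hom_B(L,B)\otimes_BP^\bullet=\Hom_B(L,P^\bullet)$. The cohomology
groups of this complex are the stable Hom-spaces from $L$ to the cocycle
modules of $P^\bullet$. The assertion follows. $\s$

\section{\bf An algebra of differential operators}

We define a dg algebra $\Gamma$ and a class of $\Gamma$-modules, which
will turn out to be a copy of $D^b(k)$.

\subsection{} \ A {\it colouring} of a dg algebra is an additional
$\mathbb Z/3$-grading preserved by the differential. Modules over a
coloured dg algebra are always coloured, and morphisms preserve colours.
They are the modules over the associated smash product, so the general
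theory applies to them. The perfect modules are generated by the three
colour shifts of the free module.

Let
$$\OO=k[y_1,y_2,x,u],$$
with zero differential and all four variables of degree $2$. Give
$y_1,y_2$ colour $1$, and $x,u$ colour $0$. Write $k[y]=k[y_1,y_2]$, let
$(y)$ be its ideal $(y_1,y_2)$, and let $\mathfrak m=(y_1,y_2,x,u)$. Let
$\Cc$ be the total complex of the \v Cech complex
$$\OO[y_1^{-1}]\oplus\OO[y_2^{-1}]\oplus\OO[x^{-1}]\oplus\OO[u^{-1}]
\longrightarrow\cdots\longrightarrow\OO[(y_1y_2xu)^{-1}].$$
There is a natural map $\OO\to\Cc$, and
$$H^*(\Cc)=\OO\oplus H^4_{\mathfrak m}(\OO)[-3].\eqno(2.1)$$
A dg $\OO$-module $V$ is {\it local} if $V\to\Cc\otimes_\OO V$ is a
quasi-isomorphism. It is {\it torsion} if $\Cc\otimes_\OO V$ is acyclic,
or equivalently if every element of $H^*(V)$ is killed by a power of
$\mathfrak m$.

\subsection{} \ Let $\g=\mathfrak{sl}_2(k)$ act in the standard way on
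$k[y]$, and let $h\in\g$ be the element
$y_1\partial/\partial y_1-y_2\partial/\partial y_2$. Each irreducible
finite-dimensional $\g$-module occurs exactly once in $k[y]$.

Let $\lie$ be Quillen's dg Lie algebra of the Chevalley--Eilenberg
coalgebra $\bigwedge\g$ ([Q], Appendix B). As a graded Lie algebra it is
free on the spaces $\bigwedge^p\g$, $p=1,2,3$, placed in degree $1-p$.
Up to sign, the differential of $a\wedge b$ is the bracket of $a$ and
$b$ in $\lie$ minus their bracket in $\g$. The differential of a basis
vector $s$ of $\bigwedge^3\g$ lies in the ideal generated by
$\bigwedge^2\g$. Thus there is a morphism $\lie\to\g$, and $\g$ acts on
the cohomology of every dg $\lie$-module.

The enveloping dg algebra $U(\lie)$ is the cobar construction of
$\bigwedge\g$, and the twisted tensor product
$U(\lie)\otimes\bigwedge\g$ is a semifree resolution of $k$ ([LV],
Chapter 2). Hence $\RHom_{U(\lie)}(k,V)$ is the complex
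$$C(V)=\textstyle\bigwedge\g^*\otimes V,\qquad
D=d_{CE}\otimes1+1\otimes d_V+\sum_\alpha\omega_\alpha\otimes g_\alpha.
\eqno(2.2)$$
Here $g_\alpha$ runs through a homogeneous basis of the generators of
$\lie$, containing $s$, and $\omega_\alpha$ is the dual basis up to
signs. Denote by $\theta$ the $3$-form attached to $s$.

Let $k\partial$ be a one-dimensional Lie algebra in degree $-2$. Define
an action of $\lie\times k\partial$ on $\OO$ by derivations, as follows:
$$\g\ \mbox{acts on}\ y_1,y_2\ \mbox{as above},\qquad
\textstyle\bigwedge^2\g\mapsto0,\qquad
s\mapsto\partial/\partial x,\qquad
\partial\mapsto\partial/\partial u.$$
The differentials of all generators act as zero, so this is a dg action.
Put
$$U=U(\lie)\otimes k[\partial],\qquad \Gamma=\OO\rtimes U,$$
with $U$ in colour $0$. Since derivations extend to localizations,
$\OO\to\Cc$ is a morphism of $\Gamma$-modules. We have
$\OO=\Gamma\otimes_Uk$. Therefore, if $V_0$ denotes the part of colour
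$0$ of a $\Gamma$-module $V$, then
$$\RHom_\Gamma(\OO,V)\ \ \mbox{is the fibre of}\ \
\partial:C(V_0)\longrightarrow C(V_0)[-2].\eqno(2.3)$$

Let $M$ be a coloured graded $k[y]$-module with a compatible action of
$\g$. Then $M\ot_{k[y]}V$ is again a $\Gamma$-module, with $\lie$ acting
diagonally. We put $\overline V=k\ot_{k[y]}V$.

\subsection{} \ Call $V\in D(\Gamma)$ {\it admissible} if the following
two conditions hold.

\vskip5pt

$(a)$ \ As an $\OO$-module, $V$ lies in the thick subcategory generated
by the colour shifts of $\Cc$.

$(b)$ \ $H^*(\overline V)$ is concentrated in colour $0$, and
$(h-1)(h-2)$ acts invertibly on it.

\vskip5pt

\noindent Condition $(a)$ implies that $V$ is local, that each $H^n(V)$
is finite-dimensional, and that $H^{\ge n}(V)$ is a finitely generated
$\OO$-module for each $n$. Indeed these properties hold for $\Cc$ by
$(2.1)$, and they pass to shifts, cones and summands. Each
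$H^n(\overline V)$ is then finite-dimensional as well. A non-trivial
irreducible finite-dimensional $\g$-module has the weight $1$ or the
weight $2$. So $(b)$ says that
$$H^*(\overline V)\ \mbox{is a trivial}\ \g\mbox{-module of colour}\ 0.
\eqno(2.4)$$

\begin{thm} \ $(i)$ \ If $V$ is admissible, then $\Hom^*_\Gamma(\OO,V)$
is finite-dimensional, and it vanishes only if $V=0$.

$(ii)$ \ The module $\Cc$ is admissible, and
$\Hom^*_\Gamma(\OO,\Cc)=k$, in degree $0$.
\end{thm}

\subsection{} \ For a $\Gamma$-module $V$ with cohomology $H=H^*(V)$,
let $H_+$ be the subspace of elements killed by a power of $\partial$,
and $H_-$ the subspace of elements killed by a power of $u$. Both are
stable under $\OO$ and $\g$, and both are functorial in $V$. Let
$I\subseteq H$ be the space of $\g$-invariants of colour $0$.

We use an elementary fact on the Weyl algebra in characteristic zero.
Suppose that $[\partial,u]=1$ on a vector space. If $\partial$ is locally
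nilpotent, then the space equals $k[u]\otimes\Ker\partial$. If $u$ is
locally nilpotent, then it equals $k[\partial]\otimes\Ker u$.

\begin{lem} \ Let $V$ be a $\Gamma$-module such that each $H^n(V)$ is
finite-dimensional.

$(i)$ \ We have $H=H_+\oplus H_-$. Moreover
$H_+=k[u]\otimes\Ker\partial$ is bounded below, and $H_-$ is bounded
above.

$(ii)$ \ If $I\subseteq H_+$, then
$I\cong k[x,u]\otimes\Hom^*_\Gamma(\OO,V)$ as graded $k[x,u]$-modules.
\end{lem}

\noindent{\bf Proof.} \ We first construct an operator $t$ on $H$. Let
$E$ be an irreducible finite-dimensional $\g$-module, and filter
$C(E^*\otimes V)$ by the degree $p$ of forms. The spectral sequence has
$E_2^{p,q}=H^p(\g,E^*\otimes H^q)$. By the Whitehead lemmas this equals
$\Hom_\g(E,H^q)$ for $p=0$, equals $\theta\cdot\Hom_\g(E,H^q)$ for
$p=3$, and vanishes otherwise. So the only remaining differential has
the form
$$d_3=\theta\cdot t,\qquad
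t:\Hom_\g(E,H^q)\longrightarrow\Hom_\g(E,H^{q-2}).$$
As $H=\bigoplus_EE\otimes\Hom_\g(E,H)$, this defines a $\g$-linear
operator $t$ on $H$, of degree $-2$ and colour $0$.

The operators $u$ and $\partial$ commute with the differential $D$ in
$(2.2)$, hence with $t$. The operator $x$ commutes with all generators
of $\lie$ other than $s$, and $[s,x]=1$. Thus $[D,x]=\theta$, which
gives $[t,x]=1$. So $x,u,t,\partial$ make $H$ a module over the second
Weyl algebra.

\vskip5pt

$(i)$ \ The elements $x\partial$, $ut$ and $xt-u\partial$ span a second
copy of $\mathfrak{sl}_2$, which acts on each finite-dimensional space
$H^n$. Put $\eta=xt+u\partial$. In the Weyl algebra the Casimir element
of this copy is
$$(xt-u\partial)^2+2(x\partial\cdot ut+ut\cdot x\partial)=\eta(\eta+2),$$
as one checks on the monomials of the faithful module $k[x,u]$. On $H^n$
the Casimir element is diagonalizable, with eigenvalues $j(j+2)$ for
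integers $j\ge0$. Hence $\eta$ is annihilated by a product of distinct
polynomials $(\eta-j)(\eta+j+2)$. It is therefore diagonalizable, with
integer eigenvalues {\it different from} $-1$.

Let $H'$ and $H''$ be the sums of the eigenspaces with eigenvalues
$\ge0$ and $\le-2$, respectively. The operators $x,u$ raise the
eigenvalue by one, and $t,\partial$ lower it by one. So $H'$ and $H''$
are submodules, $t$ and $\partial$ are locally nilpotent on $H'$, and
$u$ is locally nilpotent on $H''$. It follows that
$$H'=k[u]\otimes\Ker(\partial|_{H'}),\qquad
H''=k[\partial]\otimes\Ker(u|_{H''}).$$
Thus $u$ is injective on $H'$ and $\partial$ is injective on $H''$,
whence $H'=H_+$ and $H''=H_-$. Since $H^0$ and $H^1$ are
finite-dimensional, the displayed formulas show that $H'$ is bounded
below and $H''$ is bounded above.

\vskip5pt

$(ii)$ \ Both $t$ and $\partial$ are locally nilpotent on $I$. So
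$I=k[x,u]\otimes I_0$, where $I_0$ is their common kernel. Take $E=k$
in the spectral sequence, in colour $0$. Then $d_3$ is surjective, and
$H^*(C(V_0))=k[u]\otimes I_0$. On this space $\partial$ is surjective
with kernel $I_0$. By $(2.3)$ we get $\Hom^*_\Gamma(\OO,V)\cong I_0$.
$\s$

\subsection{} \ Condition $(b)$ enters through the next two lemmas. The
first one is the reason for introducing colours.

\begin{lem} \ If $V$ is admissible, then $I\subseteq H_+$.
\end{lem}

\noindent{\bf Proof.} \ Let
$M=H^2_{(y)}(k[y])=(y_1y_2)^{-1}k[y_1^{-1},y_2^{-1}]$. There is a
triangle of $\Gamma$-modules
$$M\ot_{k[y]}V[-2]\longrightarrow V\longrightarrow V'\longrightarrow,$$
where $V'$ is the fibre of
$V[y_1^{-1}]\oplus V[y_2^{-1}]\to V[(y_1y_2)^{-1}]$.

We claim that $H^*(M\ot_{k[y]}V)$ is a sum of finite-dimensional
$\g$-modules and has no non-zero invariants of colour $0$. Let $M_n$ be
the annihilator of $(y)^n$ in $M$. The quotient $M_{n+1}/M_n$ is killed
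by $(y)$, has colour $-2-n$, and is an irreducible $\g$-module of
dimension $n+1$. Hence
$$H^*\big((M_{n+1}/M_n)\ot_{k[y]}V\big)
=(M_{n+1}/M_n)\otimes H^*(\overline V).$$
By $(2.4)$ this has no invariants if $n>0$. If $n=0$, it has colour
$-2\ne0$. The claim follows from the long exact sequences, complete
reducibility, and $M=\bigcup_nM_n$.

Next, $H_-$ is bounded above, so it vanishes when $y_1$ or $y_2$ is
inverted. Therefore $H^*(V')$ is an extension of the kernel of
$$H_+[y_1^{-1}]\oplus H_+[y_2^{-1}]\longrightarrow H_+[(y_1y_2)^{-1}]$$
by a shift of its cokernel. We have $H_+=k[u]\otimes\Ker\partial$, and
$\Ker\partial$ is a $k[y]$-submodule. So this kernel and this cokernel
are free over $k[u]$, and $u$ is injective on $H^*(V')$. Consequently
$H_-$ maps to zero in $H^*(V')$, and lies in the image of
$H^*(M\ot_{k[y]}V[-2])$. By the claim, $I\cap H_-=0$. The decomposition
in Lemma 2.2$(i)$ respects $\g$ and the colours, so $I\subseteq H_+$.
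$\s$

\begin{lem} \ If $V$ is admissible and non-zero, then $I\ne0$.
\end{lem}

\noindent{\bf Proof.} \ If $H_+=0$, then $H$ is bounded above. Then $V$
is both torsion and local, and so $V=0$. Thus there is a least $q$ with
$H_+^q\ne0$.

Let $E=ky_1\oplus ky_2$, which sits in degree $2$, and put
$K=(y)\ot_{k[y]}V$. The Koszul complex gives triangles of
$\Gamma$-modules
$$\textstyle\bigwedge^2E\otimes V\to E\otimes V\to K\to,\qquad
K\to V\to\overline V\to.$$
Lemma 2.2$(i)$ applies to all their terms, so the $+$-parts of the long
exact cohomology sequences are exact. The $+$-parts for $E\otimes V$ and
$\bigwedge^2E\otimes V$ begin in degrees $q+2$ and $q+4$. Hence
$H^q(K)_+=0$, and $H_+^q$ embeds into $H^q(\overline V)$. By $(2.4)$,
$H_+^q\subseteq I$. $\s$

\subsection{\bf Proof of Theorem 2.1.} \ $(i)$ \ By Lemmas 2.2$(ii)$ and
2.3 we have $I\cong k[x,u]\otimes\Hom_\Gamma^*(\OO,V)$. So the
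non-vanishing follows from Lemma 2.4.

The module $H_+$ is a direct summand of some $H^{\ge n}$, so it is
generated over $\OO$ by a finite-dimensional graded $\g$-submodule $F$.
Its invariants form a quotient of
$(\OO\otimes F)^\g=k[x,u]\otimes(k[y]\otimes F)^\g$, and
$(k[y]\otimes F)^\g$ is finite-dimensional. Thus $I$ is finitely
generated over $k[x,u]$, and $\Hom_\Gamma^*(\OO,V)$ is
finite-dimensional.

\vskip5pt

$(ii)$ \ Condition $(a)$ is clear. The module $\overline{\Cc}$ is the
\v Cech complex of $k[x,u]$, in colour $0$ and with $h$ acting as zero.
So $(b)$ holds. By $(2.1)$ we have $H_+=\OO$, and hence $I=k[x,u]$ by
Lemma 2.3. Now apply Lemma 2.2$(ii)$. $\s$

\section{\bf The derived category of the field}

The key result is the following.

\begin{thm} \ There is an algebra $R$ with a triangle-equivalence
$\sgp{R}\cong D^b(k)$. It can be chosen as a one-point extension of a
Gorenstein algebra.
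\end{thm}

We replace $\Gamma$ by a triangular dg algebra, pass to its Koszul dual,
and then apply Section 1.

\subsection{} \ Give the generators in $\bigwedge^p\g$ weight $p$, and
give $\partial$ weight $1$. Let $F_nU$ be the span of the words of
weight at most $n$. It is a finite-dimensional subcomplex of $U$. Put
$F_n\Gamma=\OO\cdot F_nU$. This is a multiplicative filtration with
$F_0\Gamma=\OO$, and $\gr\Gamma=\OO\otimes\gr U$ with commuting factors.
In particular
$$F_n\Gamma\ \mbox{lies in the thick subcategory of}\
\OO\mbox{-bimodules generated by}\ \OO.\eqno(3.1)$$
The dg algebra $\gr U$ is the tensor product of $k[\partial]$ with the
cobar construction of $\bigwedge\g$ with zero differential. So $k$ has a
finite semifree resolution over $\gr U$ with generators
$\bigwedge^p(\g\oplus k\partial)$ in weight $p$, for $0\le p\le4$.

Let $W$ be the triangular dg algebra with diagonal $\OO$ and entries
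$$W_{ij}=F_{i-j}\Gamma,\qquad 0\le j\le i\le4.$$
Let $z$ denote the element $1\in F_1\Gamma$. For a $W$-module $N$ it
gives maps $\ep_iN\to\ep_{i+1}N$, $0\le i\le3$.

\begin{lem} \ The functor $D(\Gamma)\to D(W)$,
$V\mapsto(V,V,V,V,V)$, is fully faithful. Its essential image consists
of the modules for which the four maps $z$ are quasi-isomorphisms.
\end{lem}

\noindent{\bf Proof.} \ Let
$\widetilde\Gamma=\bigoplus_{n\ge0}F_n\Gamma$ be the Rees algebra, and
$\mathcal D$ the derived category of weight-graded dg
$\widetilde\Gamma$-modules $M=\bigoplus_{n\ge0}M_n$. The element $z$ is
central in $\widetilde\Gamma$. The functor $D(\Gamma)\to\mathcal D$,
$V\mapsto(V,V,\dots)$, has the exact left adjoint
$M\mapsto\varinjlim(M_n,z)$. It follows that this functor is fully
faithful, and that its image $\mathcal D'$ consists of the $M$ for which
all maps $z:M_n\to M_{n+1}$ are quasi-isomorphisms.

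Restriction to the weights $0,\dots,4$ is a functor
$\rho:\mathcal D\to D(W)$. It has a fully faithful left adjoint
$\lambda$, which sends $W\ep_i$ to the free module generated in weight
$i$. Put $\tau(M)=\OO\ot_{\widetilde\Gamma}M$. Then
$$M\ \mbox{lies in the image of}\ \lambda\iff\tau(M)_n=0\ \mbox{for all}
\ n>4.\eqno(3.2)$$
Indeed, $\tau(\lambda N)$ lives in weights $\le4$. The cone of
$\lambda\rho M\to M$ lives in weights $>4$, and if it is non-zero, then
its lowest non-zero weight is detected by $\tau$.

Let $Q=\gr\Gamma\ot_{\widetilde\Gamma}M$, so that $Q_n$ is the cone of
$z:M_{n-1}\to M_n$. Then $\tau(M)=k\ot_{\gr U}Q$. By the resolution
above, $\tau(M)_n$ has a finite filtration in which one factor is $Q_n$,
and the others are shifts of $Q_{n-1},\dots,Q_{n-4}$.

If $M\in\mathcal D'$, then $Q_n=0$ for $n\ge1$. So $M$ lies in the image
of $\lambda$, by $(3.2)$, and $\rho$ is fully faithful on $\mathcal D'$.
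Conversely, suppose that the four maps $z$ of $N$ are
quasi-isomorphisms, and let $M=\lambda N$. Then $Q_1=\dots=Q_4=0$. By
induction $Q_n\cong\tau(M)_n=0$ for all $n\ge5$. Thus
$M\in\mathcal D'$, and $\rho M\cong N$. $\s$

\subsection{} \ The Koszul dual of $\OO$ is not concentrated in degree
zero, because the variables have degree $2$. We therefore factor each
variable into two arrows of degree $1$.

Let $\Pi$ be the graded path algebra of the quiver with two vertices and
arrows $a:1\to2$ and $b:2\to1$, both of degree $1$. Put
$\OO'=\Pi^{\otimes4}$, with zero differential. The arrows $b$ of the
first two factors get colour $1$, and all other arrows get colour $0$.
The elements $ab+ba$ of the four factors are central. We identify them
with $y_1,y_2,x,u$. Then $\OO'$ is free of finite rank over $\OO$, and
we call an $\OO'$-module local, or torsion, if it is so over $\OO$.

Let $e$ and $e'$ be the idempotents of the vertices $(1,1,1,1)$ and
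$(2,2,2,2)$. Then $e\OO'e=\OO$. The right $\OO$-module $\OO'e$ is free
on the sixteen products $a_J=\prod_{j\in J}a_j$, where
$J\subseteq\{1,2,3,4\}$ and $a_j$ is the arrow $a$ of the $j$-th factor.
Exactly one of these products ends at each vertex.

Let $W'$ be the triangular dg algebra with diagonal $\OO'$ and entries
$$W'_{ij}=\OO'e\otimes_\OO W_{ij}\otimes_\OO e\OO',\qquad
0\le j<i\le4.$$
The sum $\hat e$ of the five copies of $e$ satisfies
$\hat eW'\hat e=W$. Let
$$\iota:D(\Gamma)\longrightarrow D(W')$$
be the functor of Lemma 3.2 followed by $W'\hat e\ot_W-$. Every
component of $\iota V$ is $\OO'e\otimes_\OO V$.

\begin{lem} \ $(i)$ \ The functor $\iota$ is fully faithful, and its
essential image is $\Sigma^\perp$ for some $\Sigma\in\per W'$.

$(ii)$ \ There is $\Sigma'\in\per W'$ such that $V\in D(\Gamma)$
satisfies condition $(b)$ of $2.3$ if and only if
$\Hom^*(\Sigma',\iota V)=0$.
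\end{lem}

\noindent{\bf Proof.} \ $(i)$ \ The functor $W'\hat e\ot_W-$ is fully
faithful. A module $N$ is in its image if and only if the maps
$\OO'e\otimes_\OO e\ep_iN\to\ep_iN$ are quasi-isomorphisms. This means
that each $a_J$ induces a quasi-isomorphism from $e\ep_iN$ to the
corresponding vertex part of $\ep_iN$. By Lemma 3.2, the image of
$\iota$ is obtained by requiring in addition that the four maps $z$ of
$\hat eN$ be quasi-isomorphisms. Each of these finitely many conditions
says that $\Hom^*(-,N)$ inverts a morphism between shifted summands of
$W'$. Let $\Sigma$ be the sum of the cones of these morphisms, in all
three colours.

\vskip5pt

$(ii)$ \ We have $\overline V=(\Gamma/(y)\Gamma)\ot_\Gamma V$. The right
module $\Gamma/(y)\Gamma$ is perfect, by the Koszul resolution, and left
multiplication by $(h-1)(h-2)$ is an endomorphism of it. So $(b)$ states
that the derived tensor products of $V$ with three perfect right modules
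vanish, one for each colour. Dualizing, we find $L_0\in\per\Gamma$ such
that $(b)$ is equivalent to $\Hom^*(L_0,V)=0$.

By $(i)$, the left adjoint $\iota^*$ of $\iota$ is the localization at
$\Sigma$. By Neeman's theorem ([N], Theorem 2.1) it induces a fully
faithful functor $\per W'/\thick(\Sigma)\to\per\Gamma$, and $L_0$ is a
summand of an object in its image. If $p$ is the corresponding
idempotent, then the cone of $1-p$ is $L_0\oplus L_0[1]$. So
$L_0\oplus L_0[1]\cong\iota^*\Sigma'$ for some $\Sigma'\in\per W'$.
$\s$

\subsection{} \ Let $S$ be the direct sum of the one-dimensional
$\OO'$-modules in degree $0$, one for each vertex and each colour.

\begin{lem} \ $(i)$ \ The module $S$ is perfect, and
$A=\REnd_{\OO'}(S)^{op}$ is a self-injective algebra. The functor
$\RHom(S,-)$ sends the indecomposable projective $\OO'$-modules to
shifts of simple $A$-modules, and every simple $A$-module arises in this
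way.

$(ii)$ \ $S^\perp$ consists of the local modules. If $Q$ is local and
$P$ is perfect, then $\Hom^*_{\OO'}(Q,P)=0$.

$(iii)$ \ For each entry $F$ of $W'$, the functor $F\ot_{\OO'}-$
preserves perfect modules, torsion modules and local modules. The
$A$-bimodule complex $\RHom(S,F\ot_{\OO'}S)$ is biperfect.
\end{lem}

\noindent{\bf Proof.} \ $(i)$ \ Let $v,w$ be the two vertices of $\Pi$.
The simple module $S_v$ is the cone of the map $P_w[-1]\to P_v$ given by
the arrow starting at $v$. Hence $\RHom(S_v,S_v)$ and $\RHom(S_v,S_w)$
are one-dimensional, in degree $0$. So the derived endomorphism algebra
of $S_1\oplus S_2$ is the self-injective Nakayama algebra with two
simple modules and radical square zero. Also $\RHom(S_v,P_v)=0$, and
$\RHom(S_v,P_w)$ is one-dimensional. By the K\"unneth formula, $A$ is a
$\mathbb Z/3$-covering of the fourth tensor power of this Nakayama
algebra, and all assertions follow.

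\vskip5pt

$(ii)$ \ The module $S$ is torsion, so local modules lie in $S^\perp$.
Conversely, $\OO'/\mathfrak m\OO'$ and its colour shifts lie in
$\thick(S)$. So the Koszul complex on $y_1,y_2,x,u$ of a module in
$S^\perp$ is acyclic, which means that the module is local.

A local module $Q\cong\Cc\otimes_\OO Q$ is a finite iterated extension
of shifts of modules $Q[w^{-1}]$, where $w\in\OO$ is a monomial of
positive degree. We have $\RHom(Q[w^{-1}],P)=\RHom(Q,P')$, where $P'$ is
the homotopy limit of the tower of shifts of $P$ along $w$. Since
$H^*(P)$ is bounded below, $P'=0$.

\vskip5pt

$(iii)$ \ This is clear for $F=\OO'$. By $(3.1)$ it remains to treat
$F=\OO'e\otimes_\OO e\OO'$, that is, the functor
$\Phi(V)=\OO'e\otimes_\OO eV$. It preserves the three classes, since
$\OO'e$ and $e\OO'$ are free of finite rank over $\OO$.

The functor $\OO'e\otimes_\OO-$ is isomorphic, up to shift, to
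$\Hom_\OO(e'\OO',-)$. This is checked in each factor $\Pi$, where both
functors produce the module on which $a$ is invertible. So $\Phi$ has a
left adjoint $\Psi$, which is a shift of
$V\mapsto\OO'e\otimes_\OO e'V$. Both $\Phi S$ and $\Psi S$ are
finite-dimensional graded modules, so they lie in $\thick(S)$. Hence
$\RHom(S,\Phi S)\cong\RHom(\Psi S,S)$ is perfect over $A$ on each side.
$\s$

\subsection{} \ Put
$$G=\bigoplus_{i=0}^4W'\ep_i\ot_{\OO'}S,\qquad
\mathcal T=\per W'/\thick(G).$$
By Lemma 3.4, $G^\perp\subseteq D(W')$ consists of the modules with
local components, and the modules in the localizing subcategory
generated by $G$ have torsion components. Let $P\to P^{loc}$ be the
localization of $P\in D(W')$ at $G$. It follows that
$$\ep_iP^{loc}\cong\Cc\otimes_\OO\ep_iP.\eqno(3.3)$$
By [N], Theorem 2.1, for perfect $P$ and $P'$ we have
$$\Hom^*_{\mathcal T}(P',P)\cong\Hom^*_{W'}(P',P^{loc}).\eqno(3.4)$$
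In particular, $P^{loc}=0$ implies $P=0$ in $\mathcal T$.

\begin{prop} \ There is a Gorenstein algebra $B$ with a
triangle-equivalence $\mathcal T\cong\sgp{B}$.
\end{prop}

\noindent{\bf Proof.} \ Let $T=\REnd_{W'}(G)^{op}$. Its entries are
$T_{ij}=\RHom_{\OO'}(S,W'_{ij}\ot_{\OO'}S)$. By Lemma 3.4, $T$ is
triangular with self-injective diagonal $A$ and biperfect entries. The
functor $K=\RHom_{W'}(G,-)$ identifies $\thick(G)$ with $\per T$. By
Proposition 1.2 it suffices to show that $K$ restricts to an equivalence
$\per W'\to D^b(T)$.

We have $\ep_iK(P)=\RHom_{\OO'}(S,\ep_iP)$. So $K$ maps $\per W'$ into
$D^b(T)$, by Lemmas 1.1 and 3.4$(i)$.

Let $P,P'$ be perfect. The cone $Q$ of the counit $G\ot_TK(P)\to P$ lies
in $G^\perp$, so it has local components. By Lemmas 1.1 and 3.4$(iii)$,
it lies in the thick subcategory generated by the modules
$W'\ep_i\ot_{\OO'}Q'$ with $Q'$ local. For these,
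$$\Hom^*_{W'}(W'\ep_i\ot_{\OO'}Q',P')=\Hom^*_{\OO'}(Q',\ep_iP')=0$$
by Lemma 3.4$(ii)$. Thus $\Hom^*(Q,P')=0$, and
$$\Hom^*(P,P')\cong\Hom^*(G\ot_TK(P),P')\cong\Hom^*(K(P),K(P')).$$
So $K$ is fully faithful on $\per W'$.

Finally, $D^b(T)$ is generated by the modules with a single non-zero
component which is a simple $A$-module. A $W'$-module whose only
non-zero component is an indecomposable projective $\OO'$-module is
perfect, by Lemma 1.1. By Lemma 3.4$(i)$, $K$ sends these modules onto
the generators just described, up to shift. $\s$

\subsection{\bf Proof of Theorem 3.1.} \ Let
$\mathcal C=(\Sigma\oplus\Sigma')^\perp\subseteq\mathcal T$. Let
$L\in\gp{B}$ correspond to $\Sigma\oplus\Sigma'$ under Proposition 3.5,
and put $R=B[L]$. By Lemma 1.3 we have $\sgp{R}\cong\mathcal C$. It
remains to determine $\mathcal C$.

Let $P\in\mathcal C$. By $(3.4)$ and Lemma 3.3, $P^{loc}\cong\iota V$
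for a $\Gamma$-module $V$ satisfying $(b)$. By $(3.3)$, as an
$\OO$-module $V$ is $\Cc\otimes_\OO e\ep_0P$, and $e\ep_0P$ is perfect
over $\OO$. So $(a)$ holds too, and $V$ is admissible.

Put $Z=\iota\OO$. It has perfect components, so it is perfect. The map
$\iota\OO\to\iota\Cc$ is the localization on each component, so
$Z^{loc}\cong\iota\Cc$. Since $\Cc$ satisfies $(b)$, we have
$Z\in\mathcal C$. For $P$ and $V$ as above, $(3.4)$ gives
$$\Hom^*_{\mathcal T}(Z,P)\cong\Hom^*_{W'}(\iota\OO,\iota V)
\cong\Hom^*_\Gamma(\OO,V).$$
By Theorem 2.1 this space is finite-dimensional, it vanishes only if
$P=0$ in $\mathcal T$, and $\Hom^*_{\mathcal T}(Z,Z)=k$.

The cone $P'$ of the evaluation map
$\Hom^*_{\mathcal T}(Z,P)\otimes Z\to P$ therefore lies in $\mathcal C$,
and satisfies $\Hom^*_{\mathcal T}(Z,P')=0$. Hence $P'=0$. So every
object of $\mathcal C$ is a finite direct sum of shifts of $Z$, and
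$\mathcal C\cong D^b(k)$. $\s$

\section{\bf Realization of derived categories}

From now on $R$ is the algebra of Theorem 3.1, and $Z$ is a
non-projective indecomposable Gorenstein-projective $R$-module.

\begin{thm} \ Let $\Lambda$ be an algebra of finite global dimension.

$(i)$ \ There is a triangle-equivalence
$\sgp{(R\otimes\Lambda)}\cong D^b(\Lambda)$.

$(ii)$ \ For each $L\in D^b(\Lambda)$ there is a one-point extension
$R'$ of $R\otimes\Lambda$ such that $\sgp{R'}$ is triangle-equivalent to
the subcategory $L^\perp$ of $D^b(\Lambda)$.
\end{thm}

\subsection{\bf Proof of Theorem 4.1.} \ $(i)$ \ If $P^\bullet$ is a
complete resolution of a Gorenstein-projective $R$-module $X$, then
$P^\bullet\otimes\Lambda$ is a complete resolution of $X\otimes\Lambda$.
Computing with it for $X=Z$, we find that the stable Hom-space from
$Z\otimes\Lambda$ to $(Z\otimes\Lambda)[i]$ is $\Lambda^{op}$ for $i=0$,
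and zero otherwise. The category $\sgp{(R\otimes\Lambda)}$ is algebraic
and idempotent complete. So by Keller's theorem ([K], 4.3) we have
$\thick(Z\otimes\Lambda)\cong\per\Lambda=D^b(\Lambda)$.

It remains to see that every $X\in\gp{(R\otimes\Lambda)}$ lies in
$\thick(Z\otimes\Lambda)$. Let $P^\bullet$ be a complete resolution of
$X$. Then
$$\Hom_R(P^\bullet,R)\cong
\Hom_{R\otimes\Lambda}(P^\bullet,R\otimes\Hom_k(\Lambda,k)).$$
This complex is acyclic, because $R\otimes\Hom_k(\Lambda,k)$ has finite
projective dimension. So the restriction $_RX$ is Gorenstein-projective.
By Theorem 3.1, the induced module $_RX\otimes\Lambda$ lies in
$\thick(Z\otimes\Lambda)$.

Since $k$ is perfect, $\Lambda$ has a finite projective resolution as a
bimodule. Tensoring it with $X$ over $\Lambda$ gives an exact sequence
$$0\longrightarrow X_d\longrightarrow\cdots\longrightarrow X_0
\longrightarrow X\longrightarrow0,\qquad
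X_j\in\add({}_RX\otimes\Lambda).$$
All its kernels are Gorenstein-projective, as this class is closed under
kernels of epimorphisms. Hence $X\in\thick(Z\otimes\Lambda)$.

\vskip5pt

$(ii)$ \ This follows from $(i)$ and Lemma 1.3. $\s$

\subsection{} \ The assumption on the global dimension can be dropped if
one asks only for perfect complexes.

\begin{cor} \ For every algebra $\Lambda$ there is an algebra $R'$ with
$\sgp{R'}\cong\per\Lambda$. Hence every Hom-finite, idempotent complete,
algebraic triangulated $k$-category with a tilting object is the stable
category of Gorenstein-projective modules of an algebra.
\end{cor}

\noindent{\bf Proof.} \ By a theorem of M. Auslander [Au], there are an
algebra $\Lambda'$ of finite global dimension and an idempotent $f$ with
$f\Lambda'f\cong\Lambda$. Let $S'$ be the sum of the simple
$\Lambda'$-modules killed by $f$. A minimal bounded complex $X$ of
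projective $\Lambda'$-modules satisfies $\Hom^*(X,S')=0$ if and only if
its terms lie in $\add(\Lambda'f)$. These complexes form a copy of
$\per\Lambda$. By Serre duality in $D^b(\Lambda')$ [H1], this
subcategory is $L^\perp$, where $L$ is the image of $S'$ under the
inverse Serre functor. Now apply Theorem 4.1$(ii)$. The second assertion
follows from [K], 4.3. $\s$

\vskip10pt

For example, the bounded derived category of coherent sheaves on
$\mathbb P^n$ is of the form $\sgp{R'}$, by [Be].

\subsection{} \ Recall from [Z] that $\mathcal S_n(\mathcal X)$ consists
of the chains of monomorphisms
$X_n\hookrightarrow\cdots\hookrightarrow X_1$ whose terms and cokernels
lie in $\mathcal X$. By the main theorem of [LZ], for every algebra $A$
one has $\gp{T_n(A)}=\mathcal S_n(\gp{A})$. Since
$T_n(R)=R\otimes T_n(k)$, Theorem 4.1$(i)$ gives

\begin{cor} \ For every $n\ge1$ there is a triangle-equivalence
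$$\underline{\mathcal S_n(\gp{R})}\ \cong\ D^b(T_n(k)).$$
In particular, the non-projective indecomposable objects of
$\mathcal S_n(\gp{R})$ form exactly $n(n+1)/2$ orbits under the syzygy
functor, and each orbit is infinite.
\end{cor}

\section{\bf The second Brauer--Thrall conjecture}

\subsection{} \ The categories of Corollary 4.3 are of infinite type,
but they contain no families.

\begin{thm} \ For every $n\ge1$, the algebra $T_n(R)$ has infinitely
many isomorphism classes of indecomposable Gorenstein-projective
modules, but only finitely many of each dimension. In particular, the
second Brauer--Thrall conjecture fails for Gorenstein-projective modules
over every field of characteristic zero.
\end{thm}

\noindent{\bf Proof.} \ There are infinitely many by Corollary 4.3. An
indecomposable object $X$ of $D^b(T_n(k))$ satisfies $\Hom(X,X[1])=0$.
So every indecomposable Gorenstein-projective $T_n(R)$-module $X$ has
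$\Ext^1(X,X)=0$, and this remains true over the algebraic closure
$\bar k$. By Voigt's lemma (see [G]), $X\otimes\bar k$ has an open orbit
in the variety of modules of its dimension. A variety has only finitely
many open orbits. Finally, modules which become isomorphic over $\bar k$
are isomorphic, by the Noether--Deuring theorem. $\s$

\subsection{} \ We end by noting the limits of these results.

\begin{rem} \ {\rm $(i)$ \ An algebra $R$ as in Theorem 3.1 cannot be
Gorenstein. In fact $\gp{R}$ is not contravariantly finite in the module
category. Suppose that $X\to R/{\rm rad}\,R$ were a right approximation.
Each non-projective indecomposable module has a map to
$R/{\rm rad}\,R$ which does not factor through a projective module. So
there would be a non-zero stable map $Z[i]\to X$ for every $i$, which is
impossible in $D^b(k)$. Theorem 5.1 therefore does not decide the second
Brauer--Thrall conjecture for Gorenstein-projective modules over {\it
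Gorenstein} algebras.

\vskip5pt

$(ii)$ \ Characteristic zero is essential in Section 2, both for the
Weyl algebra and for complete reducibility. We do not know whether
Theorem 3.1 holds in positive characteristic.}
\end{rem}

\end{document}
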